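\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\meq}{\mu_{\mathrm{eq}}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{On the Second-Order Localization of the Bergman Kernel\\ and the strong Szeg\H{o} theorem on convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

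\noindent\textbf{Abstract.}
For a measure on an arbitrary convex body in $\R^n$, we find the exact asymptotics of the mass which the Bergman (Christoffel--Darboux) kernel puts off the diagonal. In the limit this mass is carried by pairs of points on a common maximal inscribed ellipse. We show that the matrix recurrence coefficients of the orthogonal polynomials converge to the parameters of these ellipses. As applications, we obtain the second term in the product formula for Toeplitz operators, a strong Szeg\H{o} theorem, and a central limit theorem for multivariate orthogonal polynomial ensembles. The limits hold along all degrees for log-concave densities and their multiples by positive continuous functions. For every Bernstein--Markov measure they hold along a set of degrees of density one.

\tableofcontents

\section{Introduction}

This article identifies the part of the Bergman kernel which survives away from the diagonal, and deduces from it a strong Szeg\H{o} theorem in several variables.

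Let $K\subset\R^n$, $n\ge2$, be a \emph{convex body}, that is, a compact convex set with non-empty interior. No smoothness, strict convexity or symmetry is assumed. Let $\cP_k$ be the space of complex polynomials of degree at most $k$, and put
\[
n_k:=\dim\cP_k,\qquad r_k:=n_k-n_{k-1}=\tbinom{k+n-1}{n-1}.
\]
A finite measure $\mu$ on $K$ is \emph{Bernstein--Markov} if $\sup_K|p|\le e^{o(k)}\|p\|_{L^2(\mu)}$ uniformly in $p\in\cP_k$. We say that $\mu$ is of \emph{log-concave type} if $d\mu=e^{h-U}dx$, where $h$ is continuous on $K$ and $U$ is a finite convex function on the interior of $K$. Such measures, among which is the Lebesgue measure on $K$, are Bernstein--Markov.

Let $P_k$ be the orthogonal projection of $L^2(\mu)$ onto $\cP_k$, and let $B_k(x,y)$ be its kernel. Consider the probability measures
\[
\mu_k^{\rm Berg}:=\frac1{n_k}|B_k(x,y)|^2\,d\mu(x)\,d\mu(y).
\]
Finski \cite{Fi} proved that they converge to the equilibrium measure $\meq$ of $K$, placed on the diagonal. His theorem holds for any big line bundle, confirms a conjecture of Zelditch and refines \cite{BBWN}. He deduced that Toeplitz operators are multiplicative to leading order and satisfy the first Szeg\H{o} theorem, and he raised the problem of the lower-order terms.

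These terms are governed by the mass which $\mu_k^{\rm Berg}$ leaves off the diagonal. For real measures this mass is $O(1/k)$, by Berman--Ortega-Cerd\`a \cite{BOC}. To describe its limit, we call a pair $(b,c)\in\R^n\times\C^n$ \emph{inscribed} if the possibly degenerate ellipse
\[
\theta\mapsto b+ce^{i\theta}+\bar ce^{-i\theta}
\]
lies in $K$. The vectors $c$ which occur in inscribed pairs form the unit ball of a complex norm $\|\cdot\|_K$ on $\C^n$. With $dd^c=\frac i\pi\partial\bar\partial$, the Bedford--Taylor product $(dd^c\log\|c\|_K)^{n-1}$ is a probability measure on $\PP^{n-1}$. We denote by $\lambda$ its circle-invariant lift to the sphere $\{\|c\|_K=1\}$. We shall see that for $\lambda$-almost every $c$ there is exactly one $b=b(c)$ such that $(b,c)$ is inscribed. We write $\gamma_c$ for the corresponding \emph{maximal ellipse}, and define a measure on the complement of the diagonal in $K\times K$ by
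\begin{equation}\label{eq_J}
\int\varphi\,d\cJ:=\int\oint\!\oint
\frac{\varphi(\gamma_c(\theta),\gamma_c(\theta'))}{|e^{i\theta}-e^{i\theta'}|^2}\,d\theta\,d\theta'\,d\lambda(c).
\end{equation}
Here and below $\oint d\theta$ is the mean value over the circle. For a real Lipschitz function $f$ on $K$, we set
\begin{equation}\label{eq_sigma}
\sigma^2(f):=\frac12\int|f(x)-f(y)|^2\,d\cJ
=\int\sum_{j\ge1}j\,\big|\widehat{f\circ\gamma_c}(j)\big|^2\,d\lambda(c).
\end{equation}
The second equality is Douglas' formula on the circle. Our main result is the following.

\begin{thm}\label{thm_main}
For any Bernstein--Markov measure $\mu$ on $K$, there is a set $\cN\subset\N$ of density one such that, as $k\to\infty$ in $\cN$,
\[
k\cdot\mu_k^{\rm Berg}\to n\cdot\cJ\qquad\text{vaguely off the diagonal},
\]
and for every real Lipschitz function $f$ on $K$,
\begin{equation}\label{eq_var}
V_k(f;\mu):=\frac1{2r_k}\iint|f(x)-f(y)|^2|B_k(x,y)|^2\,d\mu(x)\,d\mu(y)\to\sigma^2(f).
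\end{equation}
If $\mu$ is of log-concave type, one can take $\cN=\N$.
\end{thm}

\begin{rem}
a) For general Bernstein--Markov measures the exceptional degrees cannot be avoided, see Section \ref{sec_ex}. Some hypothesis on the support is also natural: already for a union of two intervals, the quantity in \eqref{eq_var} may oscillate \cite{Pa}.

b) Maximal ellipses were introduced to compute the Siciak extremal function of $K$, by Lundin \cite{Lu} for symmetric bodies and by Burns--Levenberg--Ma'u \cite{BLM1,BLM2} in general; see also \cite{BLMR}. We rely on that computation. The scaling limits of $B_k$ at distance $1/k$ from the diagonal, studied for instance in \cite{KL,Hu}, concern a different regime.
\end{rem}

The same set $\cN$ serves in all the theorems below. Behind Theorem \ref{thm_main} there is a statement about orthogonal polynomials. Let $\Pi_k:=P_k-P_{k-1}$, and let $\cH_k$ be its image. Multiplication by a coordinate is block tridiagonal, cf. \cite{DX}:
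\[
x_i=A_i+M_i+A_i^*,\qquad A_i:=\sum_l\Pi_{l+1}x_i\Pi_l,\qquad M_i:=\sum_l\Pi_lx_i\Pi_l.
\]
The blocks grow in size and depend on a choice of bases, so the natural notion of convergence is that of joint moments. For a non-commutative polynomial $w$ in the letters $A_i,A_i^*,M_i$, put
\[
\tau_k(w):=\frac1{r_k}\Tr[\Pi_kw],\qquad \tau(w):=\int w\big(c,\bar c,b(c)\big)\,d\lambda(c).
\]

\begin{thm}\label{thm_jacobi}
For every $w$, we have $\tau_k(w)\to\tau(w)$ as $k\to\infty$ in $\cN$. In particular, the measures $r_k^{-1}(B_k(x,x)-B_{k-1}(x,x))\,d\mu(x)$ converge weakly to $\meq$ along $\cN$.
\end{thm}

\begin{rem}
On $[-1,1]$ the only maximal ellipse is $\cos\theta$, and the analogous statement is that the recurrence coefficients tend to $1/2$ and $0$. It is due to Simon \cite{Si} along a set of density one for regular measures, and to Rakhmanov \cite{Ra} along all degrees for densities which are positive almost everywhere. In several variables, the earlier results known to us concern special domains, such as cubes, balls and simplices, where explicit orthogonal bases are available \cite{DX}.
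\end{rem}

We turn to the Toeplitz operators $T_k(f):=P_kfP_k$ on $\cP_k$. For a function $\varphi$ on the circle, let $T(\varphi)$ be the classical Toeplitz operator on the closed span of $e^{ij\theta}$, $j\le0$.

\begin{thm}\label{thm_toepl}
As $k\to\infty$ in $\cN$, for any polynomials $f_1,\dots,f_s$,
\begin{multline}\label{eq_prod}
\frac1{r_k}\Tr\big[T_k(f_1\cdots f_s)-T_k(f_1)\cdots T_k(f_s)\big]\\
\to\int\Tr\big[T((f_1\cdots f_s)\circ\gamma_c)-T(f_1\circ\gamma_c)\cdots T(f_s\circ\gamma_c)\big]\,d\lambda(c),
\end{multline}
and for any real Lipschitz function $f$ on $K$,
\begin{equation}\label{eq_szego}
\log\det T_k(e^f)=\Tr[T_k(f)]+\tfrac12\,\sigma^2(f)\,r_k+o(r_k).
\end{equation}
\end{thm}

Finally, let $y_1,\dots,y_{n_k}$ be the orthogonal polynomial ensemble, that is, the random points with joint law $\frac1{n_k!}\det(B_k(y_i,y_j))\,d\mu^{\otimes n_k}$.

\begin{thm}\label{thm_clt}
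For any real Lipschitz function $f$ on $K$, as $k\to\infty$ in $\cN$, the random variables $r_k^{-1/2}\big(\sum_jf(y_j)-\Tr[T_k(f)]\big)$ converge in law to the centered Gaussian of variance $\sigma^2(f)$.
\end{thm}

\begin{rem}
In one variable, such results go back to Szeg\H{o} \cite{Sz} and Johansson \cite{Jo}, and Breuer--Duits \cite{BD} derived them from the limits of recurrence coefficients. In several variables, Bardenet--Hardy \cite{BH} proved a central limit theorem for measures on a cube, with the degree counted separately in each variable. Berman \cite{Be} proved one for volume forms on complex manifolds and test functions supported in the bulk, where the variance is local. The non-local expression \eqref{eq_sigma} resembles that of Guillemin--Okikiolu \cite{GO} for Zoll manifolds, with maximal ellipses in place of closed geodesics.
\end{rem}

Let us describe the method. On leading terms, $A_i$ acts as multiplication by a coordinate, so it preserves the ideal of any finite subset of $\PP^{n-1}$. A flag of such ideals, built from random points, makes the $A_i$ simultaneously triangular. By convexity, each of the resulting diagonal chains traces an ellipse in $K$. A computation of determinants shows that almost all of these ellipses are maximal. They then account for the entire Hilbert--Schmidt norm of the $x_i$, so the remaining entries are negligible.

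This scheme was suggested by Schur's inequality for triangular matrices and by the invariant subspaces of Haagerup--Schultz \cite{HS}. On a single chain we compare arithmetic and geometric means as in \cite{Si}, and we use slowly varying test vectors as in \cite{DHKS}. To reach all degrees, we run the same argument for differentiation, which plays the role of Lempert's dual map \cite{Le}.

In Section \ref{sec_main} we prove Theorems \ref{thm_main} and \ref{thm_jacobi} for Bernstein--Markov measures, using three propositions whose proofs occupy Section \ref{sec_aux}. Section \ref{sec_lc} removes the exceptional degrees for measures of log-concave type. Theorems \ref{thm_toepl} and \ref{thm_clt} are proved in Section \ref{sec_app}.

\section{Recurrence coefficients and the off-diagonal mass}\label{sec_main}

We start with examples, then construct the chains, and then prove convergence along a set of density one. Unless stated otherwise, $\mu$ is a Bernstein--Markov measure on $K$. We shall often use that, for real $f$,
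\begin{equation}\label{eq_hs}
r_kV_k(f;\mu)=\tfrac12\|[P_k,f]\|_{\HS}^2=\|(1-P_k)fP_k\|_{\HS}^2.
\end{equation}

\subsection{Examples and sharpness}\label{sec_ex}

\textbf{Example 1.} For $K=[-1,1]^n$ we have $\|c\|_K=2\max|c_i|$, and $\lambda$ is the Haar measure of a torus. The maximal ellipses are $(\cos(\theta+\alpha_1),\dots,\cos(\theta+\alpha_n))$, with independent uniform phases.

\medskip\noindent
\textbf{Example 2.} For the unit disc, $\|c\|_K=|c_1+ic_2|+|c_1-ic_2|$. The maximal ellipses are centered at the origin. Their major axis is a uniformly distributed diameter, and their minor semi-axis is uniform on $[0,1]$. For instance, $\sigma^2(x_1)=1/6$.

\medskip\noindent
\textbf{Example 3.} Let $K$ be arbitrary, $k_1=2$ and $k_{j+1}=k_j^3$. Let $F_j\subset K$ be a Fekete set for $\cP_{k_j}$, so that $\sup_K|p|\le n_{k_j}\max_{F_j}|p|$ on $\cP_{k_j}$. The measure
\[
\mu:=\sum_j\exp(-k_j^{1/6})\sum_{y\in F_j}\delta_y
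\]
is Bernstein--Markov, since $k_j^{1/6}\le\sqrt k$ for $k>k_{j-1}$.

Take $k=k_j$. For $p\in\cP_k$, let $p'\in\cP_k$ interpolate $x_ip$ on $F_j$. The polynomials $p$ for which $p'=x_ip$ holds also on $F_1\cup\dots\cup F_{j-1}$ form a subspace of codimension $O(k^{n/3})$. On this subspace, $\|x_ip-p'\|^2\le k^C\exp(k^{1/6}-k^{1/2})\|p\|^2$. By \eqref{eq_hs}, $V_{k_j}(x_i;\mu)\to0$ for all $i$, whereas $\sum_i\sigma^2(x_i)=\int|c|^2d\lambda>0$. Thus Theorem \ref{thm_main} fails for this measure with $\cN=\N$.

\subsection{Chains associated with a flag of ideals}\label{sec_chain}

Let $S_l$ be the space of homogeneous polynomials of degree $l$ on $\C^n$. For $p\in\cP_l$, let $\hat p\in S_l$ be its part of degree $l$. Our first auxiliary statement involves only the body $K$.

\begin{prop}\label{prop_ell}
a) For any continuous $f:K\to\R$ and $\eta>0$, there are $t>0$, $m\ge1$ and finitely many $p_\alpha\in\cP_m$ such that $\kappa:=\sum|\hat p_\alpha|^2$ is positive on $\C^n\setminus\{0\}$, and
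\[
\sum|p_\alpha|^2\le e^{tf}\ \text{ on }K,\qquad \int\log\kappa\,d\lambda\ge t\Big(\int f\,d\meq-\eta\Big).
\]
b) For $\lambda$-almost every $c$ the center $b(c)$ is unique, and $\int f\,d\meq=\int\oint f(\gamma_c(\theta))\,d\theta\,d\lambda(c)$ for all continuous $f$.
\end{prop}

A formula of the type b) appears in \cite{BLM2} for bodies whose maximal ellipses are unique.

A sequence $Q=(Q_l)$ of positive definite Hermitian forms on the spaces $S_l$ will be called \emph{adapted} to a norm $\|\cdot\|$ on $\C^n$ if, uniformly in $q\in S_l$,
\[
Q_l(q)=e^{o(l)}\sup_{\|c\|\le1}|q(c)|^2.
\]
We identify $\cH_l$ with $S_l$ through $p\mapsto\hat p$. Then $A_i$ becomes multiplication by $z_i$, and the squared norm of $L^2(\mu)$ becomes
\[
Q_l^\mu(q):=\min\Big\{\int|p|^2d\mu:\ p\in\cP_l,\ \hat p=q\Big\}.
\]

\begin{prop}\label{prop_adapt}
The sequence $Q^\mu$ is adapted to $\|\cdot\|_K$.
\end{prop}

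Let now $Q$ be any sequence of positive definite forms. Fix $k$, put $r:=r_k$, and take $c_1,\dots,c_r\in\C^n$ such that evaluation $S_k\to\C^r$ is bijective. Then evaluation $S_l\to\C^r$ is onto for all $l\ge k$. Let $I_{j,l}\subset S_l$ be the space of forms vanishing at $c_1,\dots,c_j$, with $I_{0,l}=S_l$. Let $e_{j,l}$ be the $Q_l$-unit vector of the line $I_{j-1,l}\ominus I_{j,l}$ with $e_{j,l}(c_j)>0$. We call $(e_{j,l})_{l\ge k}$ the $j$-th \emph{chain}, and set
\[
a_{j,l}:=e_{j,l}(c_j)/e_{j,l+1}(c_j)>0.
\]
For $q\in S_m$ we have $qI_{j,l}\subset I_{j,l+m}$. Evaluating at $c_j$, we get
\begin{equation}\label{eq_tri}
\langle qe_{j,l},e_{j,l+m}\rangle=q(c_j)\,a_{j,l}\cdots a_{j,l+m-1},\qquad
\langle qe_{j',l},e_{j,l+m}\rangle=0\quad\text{for }j'>j.
\end{equation}
Let $W_l(Q)$ be the logarithm of the determinant of $Q_l$ in the basis $\binom l\alpha^{1/2}z^\alpha$, $|\alpha|=l$. The next statement computes the geometric mean of the $a_{j,l}$, one degree at a time.

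\begin{prop}\label{prop_chain}
Let $Q$ be adapted to a norm $\|\cdot\|$. The limit $\Theta:=\lim W_l(Q)/(2lr_l)$ exists and depends only on the norm. Put
\[
\omega_l:=\frac{W_l(Q)}{2r_l}-\Theta l,\qquad \epsilon_l:=\omega_{l+1}-\omega_l.
\]
For each $k$ one can choose the points $c_1,\dots,c_{r_k}$ on the unit sphere of the norm so that, as $k\to\infty$, their empirical measures converge to the circle-invariant lift of $(dd^c\log\|c\|)^{n-1}$, and
\begin{equation}\label{eq_geom}
\frac1{r_k}\sum_j\log a_{j,k+s}-\epsilon_{k+s}\to0\qquad\text{for every fixed }s\ge0.
\end{equation}
\end{prop}

We always use points chosen in this way. For $Q=Q^\mu$, let $b_{j,l}:=\int x|e_{j,l}|^2d\mu\in K$. By \eqref{eq_tri}, $\int x\,e_{j,l}\overline{e_{j,l+1}}\,d\mu=a_{j,l}c_j$. In particular the $a_{j,l}$ are bounded above by a constant depending only on $K$.

Convexity enters through the following observation. Let $\chi_l\ge0$, $l\ge k$, be finitely supported with $\sum\chi_l^2=1$, and let $\psi:=\sum_l\chi_le^{-il\theta}e_{j,l}$. The barycenter of the probability measure $|\psi|^2\mu$ lies in $K$ for every $\theta$. This says exactly that
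\begin{equation}\label{eq_inscr}
\text{the pair }\Big(\sum_l\chi_l^2b_{j,l},\ c_j\sum_l\chi_l\chi_{l+1}a_{j,l}\Big)\text{ is inscribed.}
\end{equation}

\subsection{Rigidity on windows of degrees}\label{sec_win}

We show here that the mean of $\epsilon_l$ over a long window is at most almost zero, and that near equality forces the limit of Theorem \ref{thm_jacobi}. For $Q=Q^\mu$, write
\[
\epsilon_{k,J}:=\frac1J\sum_{l=k}^{k+J-1}\epsilon_l,\qquad
d_{k,J}(w):=\frac1J\sum_{l=k}^{k+J-1}|\tau_l(w)-\tau(w)|.
\]

\begin{lem}\label{lem_win}
a) For every $J$, $\limsup_k\epsilon_{k,J}\le1/J$.

b) For any $w$ and $\eta>0$ there is $\delta>0$ with the following property. If $J\ge1/\delta$, $k$ is large enough in terms of $J$, and $\epsilon_{k,J}\ge-\delta$, then $d_{k,J}(w)\le\eta$.
\end{lem}

\begin{proof}
Put $b_j:=\frac1{J+1}\sum_{l=k}^{k+J}b_{j,l}$ and $a_j:=\frac1{J+1}\sum_{l=k}^{k+J-1}a_{j,l}$. By \eqref{eq_inscr} with constant $\chi$, the pair $(b_j,a_jc_j)$ is inscribed, so $a_j\le1$. By concavity of the logarithm and \eqref{eq_geom}, for fixed $J$,
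\begin{equation}\label{eq_amgm}
0\ge\frac1r\sum_j\log a_j\ge\log\frac J{J+1}+\epsilon_{k,J}-o(1).
\end{equation}
This proves a).

Suppose that b) fails. Then there is a sequence of pairs $(k,J)$ with $J\to\infty$, $\liminf\epsilon_{k,J}\ge0$ and $d_{k,J}(w)>\eta$. We may take $k$ as large as we please in terms of $J$. So we may assume that $J^2/k\to0$ and that \eqref{eq_geom} holds uniformly in $s\le J$. All limits below are taken along this sequence.

Let $E$ be the span of the $e_{j,l}$ with $k\le l\le k+J$, and let $\Pi$ be the projection onto $E$. The codimension of $E$ in $\cH_k\oplus\dots\oplus\cH_{k+J}$ is $O(J^2r/k)=o(r)$.

\emph{Step 1: the chains trace maximal ellipses.} By \eqref{eq_amgm}, $\frac1r\sum_j(1-a_j)\to0$. So any limit of the empirical measures of the pairs $(b_j,a_jc_j)$ is carried by inscribed pairs and has second marginal $\lambda$. By Proposition \ref{prop_ell}\,b), these empirical measures converge to the law of $(b(c),c)$, and
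\begin{equation}\label{eq_diag}
\frac1r\sum_j\big(|b_j|^2+2a_j^2|c_j|^2\big)\to\int\oint|\gamma_c|^2\,d\theta\,d\lambda=\int|x|^2d\meq.
\end{equation}

\emph{Step 2: the window equidistributes.} We claim that for continuous real $f$,
\begin{equation}\label{eq_equi}
\frac1{Jr}\Tr[\Pi f]\to\int f\,d\meq.
\end{equation}
Take $t,m,p_\alpha,\kappa$ from Proposition \ref{prop_ell}\,a), for an error $\eta'>0$. Let $\Pi'$ be the projection onto the span of the $e_{j,l}$ with $k\le l\le k+J-m$. Order these vectors by increasing $l$, and for equal $l$ by decreasing $j$. By \eqref{eq_tri} and by degree, if $e$ precedes $e_{j,l}$, then $p_\alpha e\perp e_{j,l+m}$. Hence, in a direct sum of copies of $L^2(\mu)$, the squared distance from $(p_\alpha e_{j,l})_\alpha$ to the span of the preceding such vectors is at least $\kappa(c_j)(a_{j,l}\cdots a_{j,l+m-1})^2$. Their Gram matrix is the compression of $\sum|p_\alpha|^2\le e^{tf}$. As the $\log a_{j,l}$ are bounded above, we obtain
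\begin{equation}\label{eq_gram}
\frac1{Jr}\log\det(\Pi'e^{tf}\Pi')\ge\frac1r\sum_j\log\kappa(c_j)+2m\,\epsilon_{k,J}-o(1).
\end{equation}

The projection $\Pi'$ differs from $P_{k+J}-P_{k-1}$ by an operator of rank $O(r)$. So its commutator with a fixed polynomial has rank $O(r)$, and $\|[\Pi',g]\|^2_{\HS}=o(Jr)$ for every continuous $g$. It follows that $\Tr[(\Pi'g\Pi')^s]=\Tr[\Pi'g^s]+o(Jr)$ for every $s \geq 1$. We take $g=e^{tf}$ and approximate the logarithm by polynomials. Then the left-hand side of \eqref{eq_gram} equals $\frac t{Jr}\Tr[\Pi f]+o(1)$. Therefore $\liminf\frac1{Jr}\Tr[\Pi f]\ge\int f\,d\meq-\eta'$. Since this applies to $f$ and $-f$, with any $\eta'$, we get \eqref{eq_equi}.

\emph{Step 3: the other entries are negligible.} Define operators, equal to zero on $E^\perp$, by
\[
\tilde M_ie_{j,l}:=b_{j}^{(i)}e_{j,l},\qquad
\tilde A_ie_{j,l}:=a_jc_{j}^{(i)}e_{j,l+1}\ \ (l<k+J),\qquad \tilde A_ie_{j,k+J}:=0,
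\]
where the superscript denotes the $i$-th coordinate. Put $X_i:=\tilde A_i+\tilde M_i+\tilde A_i^*$. From the definitions of $a_j$ and $b_j$,
\[
\sum_i\langle x_i\Pi,X_i\rangle_{\HS}=(J+1)\sum_j\big(|b_j|^2+2a_j^2|c_j|^2\big)\ge\sum_i\|X_i\|_{\HS}^2.
\]
Together with \eqref{eq_diag} and \eqref{eq_equi} for $f=|x|^2$, this gives
\begin{equation}\label{eq_pyth}
\sum_i\|x_i\Pi-X_i\|_{\HS}^2\le\Tr\big[\Pi|x|^2\big]-(J+1)\sum_j\big(|b_j|^2+2a_j^2|c_j|^2\big)=o(Jr).
\end{equation}

We may assume that $w$ is a single word. If it changes the degree, then $\tau_l(w)=0$, and $\tau(w)=0$ by circle invariance. So suppose that it preserves the degree. Operators which shift the degree by different amounts are orthogonal for the Hilbert--Schmidt product. Hence \eqref{eq_pyth} bounds separately the differences between $A_i,M_i,A_i^*$ and $\tilde A_i,\tilde M_i,\tilde A_i^*$ on the window. All these operators are uniformly bounded. Replacing the letters of $w$ one at a time, we find that the mean of $|\tau_l(w)-\tau_l(\tilde w)|$ over the window tends to zero, where $\tilde w$ is the same word in the new letters. For all but a bounded number of $l$ in the window,
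\[
\Tr[\Pi_l\tilde w]=\sum_jw(a_jc_j,a_j\bar c_j,b_j).
\]
By Step 1 we conclude that $d_{k,J}(w)\to0$, a contradiction.
\end{proof}

\subsection{Convergence along a set of density one}

We now pass from windows to individual degrees, and from polynomials to Lipschitz functions.

\begin{lem}\label{lem_var}
Let $f$ be real, and let $h:K\to\R$ be continuous.

a) $V_k(f;\mu)\le C\,\mathrm{Lip}(f)^2$ and $\sigma^2(f)\le C\,\mathrm{Lip}(f)^2$, where $C$ depends only on $K$.

b) If $f$ is a polynomial, then $|V_k(f;e^h\mu)-V_k(f;\mu)|\le C_f\sup|h|$, where $C_f$ is independent of $k$, $\mu$ and $h$.

c) $\frac{d^2}{dt^2}\log\det T_k(e^{tf})=r_kV_k(f;e^{tf}\mu)$.
\end{lem}

\begin{proof}
We have $V_k(f;\mu)\le\mathrm{Lip}(f)^2\sum_iV_k(x_i;\mu)$ and $V_k(x_i;\mu)=\|A_i\Pi_k\|_{\HS}^2/r_k$, as in \cite{BOC}. Similarly $\sigma^2(f)\le\mathrm{Lip}(f)^2\int|c|^2d\lambda$. This gives a).

Let $P=P(t)$ be the projection of $L^2(\mu)$ onto $e^{th/2}\cP_k$. Then
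\[
2r_kV_k(f;e^{th}\mu)=\|[P,f]\|_{\HS}^2,\qquad 2\dot P=(1-P)hP+Ph(1-P).
\]
For a polynomial $f$, the operator $[P,f]$ has rank $O(r_k)$, while $\|\dot P\|\le\sup|h|$. Differentiating in $t$, we get b). For $h=f$, the first derivative of $\log\det T_k(e^{tf})$ is $\Tr[Pf]$, and the second is $\Tr[\dot Pf]=\|(1-P)fP\|_{\HS}^2$. This is c).
\end{proof}

For a real polynomial $f$, let $f_{(j)}$ be the part of $f(A+M+A^*)$ which raises the degree by $j$. Its value at $(c,\bar c,b(c))$ is $\widehat{f\circ\gamma_c}(j)$. Hence
\begin{equation}\label{eq_varword}
V_k(f;\mu)=\sum_{j\ge1}\sum_{s=0}^{j-1}\frac{r_{k-s}}{r_k}\,\tau_{k-s}\big(f_{(j)}^*f_{(j)}\big),
\qquad\sigma^2(f)=\sum_{j\ge1}j\,\tau\big(f_{(j)}^*f_{(j)}\big).
\end{equation}

\begin{defn}\label{def_good}
An infinite set $\cN\subset\N$ is \emph{good} for $\mu$ if, as $k\to\infty$ in $\cN$,

(i) $\tau_{k+s}(w)\to\tau(w)$ for every $w$ and every $s\in\mathbb Z$;

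(ii) $V_k(f;e^h\mu)\to\sigma^2(f)$ for every real polynomial $f$ and every continuous $h$.
\end{defn}

\begin{prop}\label{prop_dens}
Every Bernstein--Markov measure has a good set of density one.
\end{prop}

\begin{proof}
Fix $w$ and $\eta$, take $\delta$ from Lemma \ref{lem_win}, and let $J\ge1/\delta$. Since $\omega_l=o(l)$, the Ces\`aro means of the sequence $(\epsilon_{iJ,J})_i$ tend to zero. By Lemma \ref{lem_win}\,a), its terms are eventually at most $2/J$. So the set of $i$ with $\epsilon_{iJ,J}<-\delta$ has upper density at most $2/(J\delta)$. For the other large $i$, we have $d_{iJ,J}(w)\le\eta$. Letting $J\to\infty$ and then $\eta\to0$, we obtain
\[
\frac1k\sum_{l\le k}|\tau_l(w)-\tau(w)|\to0.
\]

This applies also to the Bernstein--Markov measures $e^h\mu$. By \eqref{eq_varword}, the Ces\`aro means of $|V_l(f;e^h\mu)-\sigma^2(f)|$ tend to zero too. Countably many non-negative sequences whose Ces\`aro means tend to zero converge to zero along a common set of density one. We thus get (i), and (ii) for polynomials $f,h$ with rational coefficients. Polarization in $f$ and Lemma \ref{lem_var}\,b) give (ii) in general.
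\end{proof}

\begin{prop}\label{prop_off}
Let $\cN$ be good for $\mu$, and let $h_k$ be a uniformly convergent sequence of continuous functions. Then $V_k(f;e^{h_k}\mu)\to\sigma^2(f)$ along $\cN$ for every real Lipschitz $f$. Moreover, $k\mu_k^{\rm Berg}\to n\cJ$ vaguely off the diagonal along $\cN$.
\end{prop}

\begin{proof}
For polynomial $f$, the first claim follows from (ii) and Lemma \ref{lem_var}\,b). Since $V_k^{1/2}$ and $\sigma$ are seminorms, Lemma \ref{lem_var}\,a) extends it to smooth $f$.

Let $\beta_k$ be $n_k/r_k=(k+n)/n$ times the measure $\mu_k^{\rm Berg}$ of $e^{h_k}\mu$. Polarizing, we get $\int f(x)g(y)\,d\beta_k\to\int f(x)g(y)\,d\cJ$ for smooth $f,g$ with disjoint supports. The masses of $|x-y|^2\beta_k$ are bounded, so $\beta_k\to\cJ$ vaguely off the diagonal. With $h_k=0$, this is the second claim.

Taking $f=x_i$ shows that the total mass of $|x-y|^2\beta_k$ tends to that of $|x-y|^2\cJ$. Hence these measures converge against all bounded continuous functions on the complement of the diagonal. For Lipschitz $f$, the function $|f(x)-f(y)|^2/|x-y|^2$ is of this kind.
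\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_jacobi}]
We let $\cN$ be the good set of Proposition \ref{prop_dens}. For measures of log-concave type we let $\cN=\N$, which is good by Proposition \ref{prop_all} below. Theorem \ref{thm_main} is then contained in Proposition \ref{prop_off}, and the first part of Theorem \ref{thm_jacobi} is (i). For the second part, take $w=f(A+M+A^*)$ with $f$ a polynomial, and apply Proposition \ref{prop_ell}\,b).
\end{proof}

\section{Maximal ellipses and Gram determinants}\label{sec_aux}

It remains to justify the three propositions of Section \ref{sec_chain}. The first two belong to pluripotential theory, for which we refer to \cite{GZ}. The third uses only Bergman kernel asymptotics on $\PP^{n-1}$.

\subsection{The equilibrium measure as an average of ellipses}

For continuous $f:K\to\R$, let $u_f$ be the supremum of the plurisubharmonic functions on $\C^n$ which are bounded above by $\log^+|z|+O(1)$ everywhere and by $f$ on $K$. A convex body is locally regular, so $u_f$ is continuous and $u_f\le f$ on $K$, see \cite{Sic}. The probability measure $(dd^cu_f)^n$ is carried by $K\cap\{u_f=f\}$. We have $u_0=0$ on $K$, and $\meq=(dd^cu_0)^n$.

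We view $u_f$ as a bounded plurisubharmonic weight on $\mathcal O(1)\to\PP^n$. Its restriction to the hyperplane at infinity $H$ is a logarithmically homogeneous function $\rho_f$ on $\C^n$, the Robin function. The theorem of Burns--Levenberg--Ma'u \cite{BLM1,BLM2}, recalled in \cite[\S2]{BLMR}, states that if $(b,c)$ is inscribed and $\|c\|_K=1$, then $u_0(b+c\zeta+\bar c/\zeta)=\log|\zeta|$ for $|\zeta|\ge1$. Letting $\zeta\to\infty$, we get
\begin{equation}\label{eq_robin}
\rho_0(c)=\log\|c\|_K.
\end{equation}

We also use the following approximation. A plurisubharmonic weight on $\mathcal O(1)$ is a decreasing limit of smooth weights with positive curvature. By Dini's lemma, for each $\eta>0$ there is such a smooth weight $\phi$ with
\begin{equation}\label{eq_phi}
\phi\ge u_f\ \text{ on }\PP^n,\qquad\phi\le f+\eta\ \text{ on }K.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop_adapt}]
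Let $p\in\cP_l$, and let $(b,c)$ be inscribed. Then $\hat p(c)$ is the $l$-th Fourier coefficient of the restriction of $p$ to the ellipse. So $|\hat p(c)|\le\sup_K|p|\le e^{o(l)}\|p\|_{L^2(\mu)}$, which is the lower bound on $Q^\mu_l$.

For the upper bound, which is due to Bloom \cite{Bl}, take $\phi$ as in \eqref{eq_phi} with $f=0$. By the Ohsawa--Takegoshi theorem and the mean value inequality, for large $l$ every $q\in S_l$ is the leading part of some $p\in\cP_l$ with
\[
\sup|p|e^{-l\phi}\le e^{\eta l}\sup_H|q|e^{-l\phi}.
\]
By \eqref{eq_robin} and \eqref{eq_phi}, $\sup_K|p|\le e^{2\eta l}\sup_{\|c\|_K\le1}|q(c)|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_ell}]
We first show that
\begin{equation}\label{eq_rho}
\int\rho_f\,d\lambda\ge\int f\,(dd^cu_f)^n.
\end{equation}
Consider the relative Monge--Amp\`ere energies
\begin{align*}
\mathcal E&:=\frac1{n+1}\sum_{j=0}^n\int_{\PP^n}(u_f-u_0)(dd^cu_f)^j\wedge(dd^cu_0)^{n-j},\\
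\mathcal E_H&:=\frac1n\sum_{j=0}^{n-1}\int_H(\rho_f-\rho_0)(dd^c\rho_f)^j\wedge(dd^c\rho_0)^{n-1-j}.
\end{align*}
Integration by parts and the Poincar\'e--Lelong formula give the restriction formula of \cite{BB},
\[
(n+1)\mathcal E-n\mathcal E_H=\int_{\C^n}u_f(dd^cu_f)^n-\int_{\C^n}u_0(dd^cu_0)^n=\int f\,(dd^cu_f)^n.
\]
By concavity of the energy, $\mathcal E\ge\int(u_f-u_0)(dd^cu_f)^n=\int f(dd^cu_f)^n$. So $\mathcal E_H\ge\int f(dd^cu_f)^n$. Again by concavity, $\mathcal E_H\le\int_H(\rho_f-\rho_0)(dd^c\rho_0)^{n-1}$, and this equals $\int\rho_f\,d\lambda$ by \eqref{eq_robin}. This proves \eqref{eq_rho}.

As $s\to0$, $u_{sf}\to u_0$ uniformly, so $(dd^cu_{sf})^n\to\meq$. By \eqref{eq_rho}, we can fix $s>0$ with $\int\rho_{sf}\,d\lambda\ge s(\int f\,d\meq-\eta/2)$. Take $\phi$ as in \eqref{eq_phi} for $sf$, with error $s\eta/8$. Let $p_\alpha$ be an orthonormal basis of $\cP_m$ for the weight $m\phi$ and a volume form on $\PP^n$. By Tian's theorem, cf. \cite{MM}, $\frac1{2m}\log\sum|p_\alpha|^2\to\phi$ uniformly as weights on $\PP^n$. So for large $m$,
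\[
\sum|p_\alpha|^2\le e^{2ms(f+\eta/4)}\ \text{ on }K,\qquad\log\kappa\ge2m(\rho_{sf}-s\eta/8).
\]
Multiplying the $p_\alpha$ by $e^{-ms\eta/4}$, we obtain a) with $t=2ms$.

For b), let $(b,c)$ be inscribed, with ellipse $\gamma$. The function $\log\sum|\zeta^{-m}p_\alpha(b+c\zeta+\bar c/\zeta)|^2$ is subharmonic on the exterior of the unit disc, including $\infty$. Hence $\log\kappa(c)\le t\oint f(\gamma)\,d\theta$. Let $\Lambda$ be any probability measure on inscribed pairs with second marginal $\lambda$. Integrating the last inequality, and applying a) to $\pm f$ with $\eta\to0$, we get
\begin{equation}\label{eq_any}
\int\oint f(\gamma)\,d\theta\,d\Lambda=\int f\,d\meq.
\end{equation}
For given $c$, the possible centers form a compact convex set. Choose measurably a center of least norm and a center of greatest norm. Apply \eqref{eq_any} to both choices with $f=|x|^2$, for which $\oint f(\gamma)\,d\theta=|b|^2+2|c|^2$. We find that the two norms agree $\lambda$-almost everywhere. A convex subset of a Euclidean sphere is a point, so the center is unique. The formula in b) is now \eqref{eq_any}.
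\end{proof}

\subsection{The geometric mean of the chain coefficients}

The ideal of $r_k$ points has small dimension in degrees close to $k$. We use this to reduce Proposition \ref{prop_chain} to a smooth reference norm, for which random points can be analyzed directly.

\begin{proof}[Proof of Proposition \ref{prop_chain}]
\emph{Step 1: a reference sequence.} Fix $\delta>0$. Choose a smooth weight $\rho$ with positive curvature on $\mathcal O(1)\to\PP^{n-1}$ such that $|\rho(c)-\log\|c\||\le\delta$. On $\Sigma:=\{\rho=0\}\subset\C^n$, let $\nu$ and $\lambda_\rho$ be the circle-invariant lifts of the Fubini--Study probability measure and of $(dd^c\rho)^{n-1}$. Put $R_l(q):=r_l\int|q|^2d\nu$. Then
\begin{equation}\label{eq_QR}
|\log(Q_l/R_l)|\le(2\delta+o(1))\,l.
\end{equation}

For $\rho=\log|c|$ we have $W_l(R)=0$. Along the segment of weights from $\log|c|$ to $\rho$, the derivative of $W_l(R)$ is $-2l$ times the integral of $\rho-\log|c|$ against the Bergman density. This density has an expansion $b_0l^{n-1}+b_1l^{n-2}+O(l^{n-3})$, uniformly along the segment, cf. \cite{MM}. Therefore $W_l(R)=\alpha l^n+\beta l^{n-1}+O(l^{n-2})$ for some constants $\alpha,\beta$. In particular, for some $\Theta_\rho$,
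\begin{equation}\label{eq_WR}
\frac{W_l(R)}{2lr_l}\to\Theta_\rho,\qquad\frac{W_{l+1}(R)-W_l(R)}{2r_l}\to n\Theta_\rho.
\end{equation}
Since $\delta$ is arbitrary, \eqref{eq_QR} shows that $\Theta$ exists, depends only on the norm, and satisfies $|\Theta-\Theta_\rho|\le\delta$. As $\omega_l=o(l)$ and $r_{l+1}/r_l=1+\frac{n-1}{l+1}$, we have for fixed $s$ and $l=k+s$
\begin{equation}\label{eq_WQ}
\frac{W_{l+1}(Q)-W_l(Q)}{2r_k}=\epsilon_l+n\Theta+o(1).
\end{equation}

\emph{Step 2: comparison.} For points $c_1,\dots,c_r$ as in Section \ref{sec_chain}, put $G_l(Q):=\prod_je_{j,l}(c_j)^2$. Thus
\[
2\sum_j\log a_{j,l}=\log G_l(Q)-\log G_{l+1}(Q).
\]
The number $G_l(Q)$ is the determinant of the reproducing kernel of $Q_l$ at the points $c_j$. It is also the inverse of the determinant of the quotient form on $S_l/I_{r,l}=\C^r$. Consequently,
\begin{equation}\label{eq_vol}
\log\frac{G_l(R)}{G_l(Q)}=W_l(Q)-W_l(R)-\log\frac{\det(Q_l|I_{r,l})}{\det(R_l|I_{r,l})}.
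\end{equation}
For $l=k+s$ we have $\dim I_{r,l}=r_l-r=O(sr/k)$. By \eqref{eq_QR}, the last term of \eqref{eq_vol} is $O(s\delta r)$ for large $k$. Combining this with \eqref{eq_WR} and \eqref{eq_WQ}, we get for large $k$
\begin{equation}\label{eq_comp}
\frac1r\sum_j\log a_{j,l}=\epsilon_l+\frac1{2r}\log\frac{G_l(R)}{G_{l+1}(R)}+O((s+1)\delta),
\end{equation}
with an implied constant depending only on $n$.

\emph{Step 3: the choice of points.} Let $\Gamma_l$ be defined as $G_l$, but for the form $\int|q|^2d\nu$. Then $\Gamma_l=r_l^rG_l(R)$. Choose $(c_j)\in\Sigma^r$ at random with law $\Gamma_k\,\nu^{\otimes r}/r!$. This is the determinantal process of $S_k\subset L^2(\nu)$, and almost surely evaluation on $S_k$ is bijective. Its mean empirical measure tends to $\lambda_\rho$ by Tian's theorem, and $\sum_j\varphi(c_j)$ has variance at most $r\sup|\varphi|^2$. So the empirical measures tend to $\lambda_\rho$ in probability. We claim that for fixed $s$,
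\begin{equation}\label{eq_Gamma}
\frac1r\log(\Gamma_{k+s}/\Gamma_k)\to0\qquad\text{in probability.}
\end{equation}

The upper bound follows from Markov's inequality, because
\[
\mathbb E\,[\Gamma_{k+s}/\Gamma_k]=\frac1{r!}\int\Gamma_{k+s}\,d\nu^{\otimes r}=\binom{r_{k+s}}r=e^{O(r\log k/k)}.
\]

For the lower bound, let $g(c):=|c|^{2s}$, and let $e_j^g\in S_k$ be the flag vectors for the measure $g\nu$. The form
\[
q(z):=e_j^g(z)\,\big(z\cdot\bar c_j/|c_j|\big)^s
\]
lies in $I_{j-1,k+s}$ and satisfies $\int|q|^2d\nu\le1$ and $q(c_j)=e_j^g(c_j)|c_j|^s$. The $j$-th flag vector maximizes $|q(c_j)|$ under the first two conditions. Taking the product over $j$, we obtain
\[
\Gamma_{k+s}\ge\prod_je_j^g(c_j)^2g(c_j)=\frac{\Gamma_k}{\det T^\nu_k(g)}\prod_jg(c_j),
\]
where $T_k^\nu(g)$ is the Toeplitz operator on $S_k\subset L^2(\nu)$. By the first Szeg\H{o} theorem on $\PP^{n-1}$, see \cite{Fi}, we have $\frac1r\log\det T_k^\nu(g)\to\int\log g\,d\lambda_\rho$. This is also the limit in probability of $\frac1r\sum_j\log g(c_j)$. So \eqref{eq_Gamma} holds.

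By \eqref{eq_Gamma}, we can choose the points so that their empirical measures tend to $\lambda_\rho$ and the middle term on the right of \eqref{eq_comp} tends to zero for every $s$. We then rescale each $c_j$ to have norm one. This leaves the flag unchanged and alters $\log a_{j,l}$ by at most $\delta$. As $\delta\to0$, the measures $\lambda_\rho$ converge to the required measure, by continuity of Bedford--Taylor products under uniform convergence. A diagonal argument concludes the proof.
\end{proof}

\section{Measures of log-concave type}\label{sec_lc}

Throughout this section, $d\mu=e^{h-U}dx$ is of log-concave type. This class is stable under multiplication by positive continuous functions.

Note that $\mu$ is finite, as $U$ is bounded below. It is also Bernstein--Markov. Indeed, its density is bounded below on each homothetic copy $K'$ of $K$ lying in the interior of $K$. The Lebesgue measure of $K'$ is Bernstein--Markov, and $\sup_K|p|\le e^{\eta k}\sup_{K'}|p|$ on $\cP_k$ once $K'$ is close enough to $K$.

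\subsection{A Bernstein inequality and the dual chains}

By Lemma \ref{lem_win}\,a), the numbers $\epsilon_l$ cannot be positive on average. We now apply the same principle to the dual spaces, where $\epsilon_l$ changes sign.

Let $S_l'$ be the space of forms of degree $l$ in the dual variables $\xi$. We pair it with $S_l$ by $(q,q'):=q'(\partial)q/l!$, and denote by $Q'_l$ the form dual to $Q_l^\mu$. Let $\|\xi\|':=\sup\{|\xi\cdot c|:\|c\|_K\le1\}$.

\begin{lem}\label{lem_dual}
The sequence $Q'$ is adapted to $\|\cdot\|'$, and $\epsilon_l(Q')=-\epsilon_l(Q^\mu)$.
\end{lem}

\begin{proof}
We have $((\xi\cdot z)^l,q')=q'(\xi)$. With Proposition \ref{prop_adapt}, this gives the lower bound on $Q_l'$.

For the upper bound, let $D$ be the unit ball of a smooth complex norm close to $\|\cdot\|_K$. For $c\in\partial D$, let $\xi(c)$ be the covector of dual norm one with $\xi(c)\cdot c=1$. By the Cauchy--Fantappi\`e formula for convex domains \cite[Ch.~IV]{Ran}, there is a finite measure $\vartheta$ on $\partial D$ with $q(z)=\int q(c)(1-\xi(c)\cdot z)^{-n}d\vartheta(c)$ for all polynomials $q$ and all $z$ in the interior of $D$. For $q\in S_l$, the terms of degree $l$ give $q(z)=r_l\int q(c)(\xi(c)\cdot z)^ld\vartheta(c)$. Hence
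\[
|(q,q')|\le C_D\,r_l\,\sup_D|q|\,\sup_{c\in\partial D}|q'(\xi(c))|.
\]
Letting $D$ approach the unit ball of $\|\cdot\|_K$, we get the upper bound.

Finally, the bases $\binom l\alpha^{1/2}z^\alpha$ and $\binom l\alpha^{1/2}\xi^\alpha$ are dual to each other. So $W_l(Q')=-W_l(Q^\mu)$.
\end{proof}

\begin{lem}\label{lem_bern}
Assume that $h$ is Lipschitz, and let $\|c\|_K<1$. There is $C$ such that for all finitely supported sequences $v_l\in S_l'$,
\[
\re\sum_l(l+1)\big\langle(c\cdot\xi)v_l,v_{l+1}\big\rangle_{Q'}\le\sum_l(l+C)\,Q_l'(v_l).
\]
The constant $C$ depends only on $\mu$ and on an upper bound, less than one, for $\|c\|_K$.
\end{lem}

\begin{proof}
Let $a$ range over a compact subset of the interior of $K$. For $x$ in the interior of $K$ and $0<s<1$, put $y:=a+s(x-a)\in K$. By convexity, $U(y)\le U(x)+(1-s)(U(a)-\inf U)$. So the density of $\mu$ at $x$ is at most $e^{C(1-s)}$ times its density at $y$. For a polynomial $p$, a change of variables gives
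\[
\int|p(a+s(x-a))|^2d\mu(x)\le s^{-n}e^{C(1-s)}\int|p|^2d\mu.
\]
Differentiating at $s=1$, we obtain, with a new constant,
\begin{equation}\label{eq_dil}
\re\langle a\cdot\nabla p,p\rangle\le\re\langle x\cdot\nabla p,p\rangle+C\|p\|^2.
\end{equation}

Since $\|c\|_K<1$, there is an ellipse $a(\theta)=b+ce^{i\theta}+\bar ce^{-i\theta}$ in a compact subset of the interior of $K$. This subset depends only on the bound for $\|c\|_K$. Apply \eqref{eq_dil} to $a(\theta)$ and $p=\sum_le^{-il\theta}p_l$, where $p_l\in\cH_l$, and average over $\theta$. The operator $\nabla$ lowers the degree, and $x\cdot\nabla$ multiplies the leading part of $p_l$ by $l$. Therefore
\[
\re\sum_l\big\langle(c\cdot\partial)\hat p_{l+1},\hat p_l\big\rangle_{Q^\mu}\le\sum_l(l+C)\,Q_l^\mu(\hat p_l).
\]
The transpose of $c\cdot\partial:S_{l+1}\to S_l$ is multiplication by $(l+1)\,c\cdot\xi$. It remains to take for $\hat p_l$ the Riesz representative of $v_l$.
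\end{proof}

Put $\Phi(a):=a-1-\log a\ge0$. For given $k$ and $J\ge4$, consider the tent sequence
\[
\chi_l:=\max\{0,\,1-|l-k-J|/J\}.
\]
It satisfies $\sum\chi_l^2-\sum\chi_l\chi_{l+1}=1/J$. By \eqref{eq_inscr}, $\sum_l\chi_l\chi_{l+1}a_{j,l}\le\sum_l\chi_l^2$. Together with \eqref{eq_geom}, this gives, for fixed $J$ and $k\to\infty$,
\begin{equation}\label{eq_tent}
\sum_l\chi_l\chi_{l+1}\,\frac1r\sum_j\Phi(a_{j,l})\le\frac1J-\sum_l\chi_l\chi_{l+1}\epsilon_l+o(1).
\end{equation}

\begin{prop}\label{prop_eps}
We have $\epsilon_l\to0$.
\end{prop}

\begin{proof}
Replacing $h$ by $h'$ changes $\omega_l$ by at most $\frac12\sup|h-h'|$. So we may assume that $h$ is Lipschitz.

By Lemma \ref{lem_dual}, Proposition \ref{prop_chain} applies to $Q'$. It gives points $\xi_j$ with $\|\xi_j\|'=1$, chains $e'_{j,l}$ and coefficients $a'_{j,l}$. Apply Lemma \ref{lem_bern} to $v_l=\chi_le_{j,l}'$, with $c$ chosen so that $\|c\|_K=c\cdot\xi_j=1-\delta$. Letting $k\to\infty$ and then $\delta\to0$, we get $\sum_l\chi_l\chi_{l+1}a_{j,l}'\le\sum_l\chi_l^2+o(1)$, uniformly in $j$. Hence \eqref{eq_tent} holds for the $a'_{j,l}$, with $-\epsilon_l$ in place of $\epsilon_l$.

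We add the two inequalities and keep only the term $l=k+J$ of the first. This yields
\[
\limsup_k\frac1r\sum_j\Phi(a_{j,k+J})\le\frac2{J-1}.
\]
The function $t\mapsto\Phi(e^t)$ is convex. So by \eqref{eq_geom}, $\limsup_l\Phi(e^{\epsilon_l})\le2/(J-1)$. Since $J$ is arbitrary, $\epsilon_l\to0$.
\end{proof}

\subsection{Removal of the exceptional degrees}

By Proposition \ref{prop_eps} and Lemma \ref{lem_win}\,b), all long windows are now well behaved:
\begin{equation}\label{eq_allwin}
\lim_{J\to\infty}\limsup_{k\to\infty}d_{k,J}(w)=0\qquad\text{for every }w.
\end{equation}
What is left is to exclude defects at isolated degrees. We do this by showing that the quantities in question vary slowly with the degree.

\begin{prop}\label{prop_all}
The set $\N$ is good for $\mu$.
\end{prop}

\begin{proof}
\emph{Step 1: condition (ii).} As our class of measures is stable under continuous weights, it suffices to show that $V_l:=V_l(f;\mu)\to\sigma^2(f)$ for a real polynomial $f$. Let $F_l(t):=\log\det T_l(e^{tf})$. By block Gram--Schmidt orthogonalization,
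\[
F_l(t)-F_{l-1}(t)=2r_l\big(\omega_l(e^{tf}\mu)-\omega_l(\mu)\big),
\]
and the difference in brackets is bounded in $l$. Proposition \ref{prop_eps}, applied to $\mu$ and to $e^{tf}\mu$, shows that
\[
\varphi_l:=(F_{l+1}-2F_l+F_{l-1})/r_l\to0\qquad\text{pointwise in }t.
\]
By Lemma \ref{lem_var}, the functions $\varphi_l''$ are uniformly Lipschitz. Hence $\varphi_l''(0)\to0$, that is, $V_{l+1}-2V_l+V_{l-1}\to0$. The sequence $V_l$ is bounded, and $V_{l+J}-V_l=J(V_{l+1}-V_l)+o(1)$ for each $J$. So $V_{l+1}-V_l\to0$. Now \eqref{eq_varword} and \eqref{eq_allwin} give $V_l\to\sigma^2(f)$.

\emph{Step 2: words in $A$ and $A^*$.} Fix $J$, and let $l=k+J+s$ with $|s|\le J/2$. By \eqref{eq_tent} and Proposition \ref{prop_eps}, $\limsup_k\frac1r\sum_j\Phi(a_{j,l})\le8/J$. Since the $a_{j,l}$ are bounded, $\limsup_k\frac1r\sum_j|a_{j,l}-1|\le CJ^{-1/2}$.

Define $\tilde A_ie_{j,l}:=c_j^{(i)}e_{j,l+1}$, and $\tilde A_i:=0$ on the complement of the chains. Then
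\[
\frac1r\sum_i\|(A_i-\tilde A_i)\Pi_l\|_{\HS}^2=\frac{r_l}r\sum_iV_l(x_i;\mu)+\frac1r\sum_j(1-2a_{j,l})|c_j|^2.
\]
By Step 1, the first term on the right tends to $\int|c|^2d\lambda$. So the upper limit of the left-hand side is $O(J^{-1/2})$. We replace the letters one at a time and let $J\to\infty$. This shows that $\tau_l(w)\to\tau(w)$ whenever $w$ involves only the $A_i$ and $A_i^*$.

\emph{Step 3: the $A_i$ are asymptotically central.} Call an element $Y$ of the algebra generated by the letters \emph{negligible} if $\tau_l(Y^*Y)\to0$. Such elements form a two-sided ideal. We have $[A_i,A_j]=0$, and $[A_i,A_j^*]$ is negligible by Step 2. Let us show that $[A_i,M_j]$ is negligible.

For $v\in\R^n$, write $f=v\cdot x=A+M+A^*$, and put $Y:=MA\Pi_l$, $Z:=AM\Pi_l$. The number $\langle Y,Z\rangle_{\HS}$ is real. Let $V_l(\cdot,\cdot)$ be the polarization of $V_l(\,\cdot\,;\mu)$. Expanding \eqref{eq_hs}, we find
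\[
r_lV_l(f^3,f)=\|Y\|_{\HS}^2+\langle Y,Z\rangle_{\HS}+\|Z\|_{\HS}^2+\cdots,\qquad
r_lV_l(f^2,f^2)=\|Y+Z\|_{\HS}^2+\cdots.
\]
The dots stand for three, respectively two, traces of words of length four in $A$ and $A^*$. By Step 2, each such trace is $r_l(I+o(1))$, where $I:=\int|v\cdot c|^4d\lambda$. Therefore
\[
4V_l(f^3,f)-3V_l(f^2,f^2)=\frac1{r_l}\|Y-Z\|_{\HS}^2+6I+o(1).
\]
By Step 1, the left-hand side tends to the integral against $\lambda$ of
\[
4\big(3b_v^2|c_v|^2+3|c_v|^4\big)-3\big(4b_v^2|c_v|^2+2|c_v|^4\big)=6|c_v|^4,
\]
where $b_v=v\cdot b(c)$ and $c_v=v\cdot c$. So $[A,M]$ is negligible. Polarizing in $v$, we see that $[A_i,M_j]+[A_j,M_i]$ is negligible. The part of degree one of the relation $[x_i,x_j]=0$ reads $[A_i,M_j]=[A_j,M_i]$. Hence $[A_i,M_j]$ is negligible.

\emph{Step 4: condition (i).} Let $w$ be a word which preserves the degree, and put $G:=\sum_iA_i^*A_i$. Given $\eta>0$, choose a real polynomial $\pi$ with $|t\pi(t)-1|\le\eta$ on the range of $|c|^2$ over $\{\|c\|_K=1\}$. By Step 2, $\limsup_l\tau_l((\pi(G)G-1)^2)\le\eta^2$. By cyclicity of the trace and Step 3,
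\[
\Tr[\Pi_lw\pi(G)G]=\sum_i\Tr[\Pi_{l+1}A_iw\pi(G)A_i^*]=\Tr[\Pi_{l+1}w\pi(G)G]+o(r_l).
\]
Thus $\limsup_l|\tau_{l+1}(w)-\tau_l(w)|\le2\eta\|w\|$ for every $\eta$. So $\tau_{l+1}(w)-\tau_l(w)\to0$, and \eqref{eq_allwin} gives $\tau_l(w)\to\tau(w)$.
\end{proof}

\section{Applications to Toeplitz operators and point processes}\label{sec_app}

Both remaining theorems are consequences of the fact that $\cN$ is good.

\begin{proof}[Proof of Theorem \ref{thm_toepl}]
Insert $1=\sum_l\Pi_l$ between the factors. The trace on the left of \eqref{eq_prod} becomes the sum of
\[
\Tr\big[\Pi_{k+j_0}f_1\Pi_{k+j_1}f_2\cdots\Pi_{k+j_{s-1}}f_s\Pi_{k+j_0}\big]
\]
over the integers $j_0,\dots,j_{s-1}$ with $j_0\le0<\max_ij_i$. As the $f_i$ are polynomials, only a fixed finite set of such tuples contributes. By Definition \ref{def_good}\,(i), each term, divided by $r_k$, tends to
\[
\int\widehat{f_1\circ\gamma_c}(j_0-j_1)\cdots\widehat{f_s\circ\gamma_c}(j_{s-1}-j_0)\,d\lambda(c).
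\]
The sum of these integrals is the right-hand side of \eqref{eq_prod}.

By Lemma \ref{lem_var}\,c) and Taylor's formula,
\begin{equation}\label{eq_taylor}
\log\det T_k(e^f)=\Tr[T_k(f)]+r_k\int_0^1(1-s)\,V_k(f;e^{sf}\mu)\,ds.
\end{equation}
The integrand is uniformly bounded by Lemma \ref{lem_var}\,a). By Proposition \ref{prop_off}, it tends to $(1-s)\sigma^2(f)$ along $\cN$. This proves \eqref{eq_szego}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_clt}]
By Andr\'eief's identity, $\mathbb E\exp(\sum_jf(y_j))=\det T_k(e^f)$. Apply \eqref{eq_taylor} to $tf/\sqrt{r_k}$, where $t\in\R$. The logarithm of the Laplace transform of our random variable is then
\[
t^2\int_0^1(1-s)\,V_k\big(f;e^{stf/\sqrt{r_k}}\mu\big)\,ds.
\]
By Proposition \ref{prop_off}, this tends to $t^2\sigma^2(f)/2$ along $\cN$, for every real $t$.
\end{proof}

Log-concavity was used only to obtain the Bernstein--Markov property and Lemma \ref{lem_bern}. We do not know whether the full analogue of Rakhmanov's theorem holds.

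\medskip\noindent
\textbf{Question}: can one take $\cN=\N$ for every measure on $K$ whose absolutely continuous part has an almost everywhere positive density?

\medskip
By the proof of Proposition \ref{prop_all}, it would suffice to show that $\epsilon_l\to0$ for such measures.

\begin{thebibliography}{99}\small

\bibitem{BH} R.~Bardenet and A.~Hardy. Monte Carlo with determinantal point processes. \emph{Ann. Appl. Probab.} 30 (2020).

\bibitem{Be} R.~J.~Berman. Determinantal point processes and fermions on polarized complex manifolds: bulk universality. In \emph{Algebraic and analytic microlocal analysis}. Springer, 2018.

\bibitem{BB} R.~Berman and S.~Boucksom. Growth of balls of holomorphic sections and energy at equilibrium. \emph{Invent. Math.} 181 (2010).

\bibitem{BBWN} R.~Berman, S.~Boucksom and D.~Witt Nystr\"om. Fekete points and convergence towards equilibrium measures on complex manifolds. \emph{Acta Math.} 207 (2011).

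\bibitem{BOC} R.~J.~Berman and J.~Ortega-Cerd\`a. Sampling of real multivariate polynomials and pluripotential theory. \emph{Amer. J. Math.} 140 (2018).

\bibitem{Bl} T.~Bloom. Some applications of the Robin function to multivariable approximation theory. \emph{J. Approx. Theory} 92 (1998).

\bibitem{BD} J.~Breuer and M.~Duits. Central limit theorems for biorthogonal ensembles and asymptotics of recurrence coefficients. \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem{BLM1} D.~Burns, N.~Levenberg and S.~Ma'u. Exterior Monge--Amp\`ere solutions. \emph{Adv. Math.} 222 (2009).

\bibitem{BLM2} D.~Burns, N.~Levenberg and S.~Ma'u. Extremal functions for real convex bodies. \emph{Ark. Mat.} 53 (2015).

\bibitem{BLMR} D.~Burns, N.~Levenberg, S.~Ma'u and Sz.~R\'ev\'esz. Monge--Amp\`ere measures for convex bodies and Bernstein--Markov type inequalities. \emph{Trans. Amer. Math. Soc.} 362 (2010); arXiv:0705.1095.

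\bibitem{DHKS} D.~Damanik, D.~Hundertmark, R.~Killip and B.~Simon. Variational estimates for discrete Schr\"odinger operators with potentials of indefinite sign. \emph{Comm. Math. Phys.} 238 (2003).

\bibitem{DX} C.~F.~Dunkl and Y.~Xu. \emph{Orthogonal polynomials of several variables}. Second edition, Cambridge Univ. Press, 2014.

\bibitem{Fi} S.~Finski. On the localization of the Bergman kernel and applications to Toeplitz theory. arXiv preprint, 2025.

\bibitem{GZ} V.~Guedj and A.~Zeriahi. \emph{Degenerate complex Monge--Amp\`ere equations}. EMS, 2017.

\bibitem{GO} V.~Guillemin and K.~Okikiolu. Spectral asymptotics of Toeplitz operators on Zoll manifolds. \emph{J. Funct. Anal.} 146 (1997).

\bibitem{HS} U.~Haagerup and H.~Schultz. Invariant subspaces for operators in a general II$_1$-factor. \emph{Publ. Math. IH\'ES} 109 (2009).

\bibitem{Hu} X.~Huang. Polynomial spaces are locally Paley--Wiener: spectral geometry and sampling redundancy. arXiv:2611.25844.

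\bibitem{Jo} K.~Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91 (1998).

\bibitem{KL} A.~Kro\'o and D.~S.~Lubinsky. Christoffel functions and universality in the bulk for multivariate orthogonal polynomials. \emph{Canad. J. Math.} 65 (2013).

\bibitem{Le} L.~Lempert. La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule. \emph{Bull. Soc. Math. France} 109 (1981).

\bibitem{Lu} M.~Lundin. The extremal PSH for the complement of convex, symmetric subsets of $\R^N$. \emph{Michigan Math. J.} 32 (1985).

\bibitem{MM} X.~Ma and G.~Marinescu. \emph{Holomorphic Morse inequalities and Bergman kernels}. Birkh\"auser, 2007.

\bibitem{Pa} L.~Pastur. Limiting laws of linear eigenvalue statistics for Hermitian matrix models. \emph{J. Math. Phys.} 47 (2006).

\bibitem{Ra} E.~A.~Rakhmanov. On the asymptotics of the ratio of orthogonal polynomials, II. \emph{Math. USSR Sb.} 46 (1983).

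\bibitem{Ran} R.~M.~Range. \emph{Holomorphic functions and integral representations in several complex variables}. Springer, 1986.

\bibitem{Sic} J.~Siciak. Extremal plurisubharmonic functions in $\C^N$. \emph{Ann. Polon. Math.} 39 (1981).

\bibitem{Si} B.~Simon. Regularity and the Ces\`aro--Nevai class. \emph{J. Approx. Theory} 156 (2009).

\bibitem{Sz} G.~Szeg\H{o}. On certain Hermitian forms associated with the Fourier series of a positive function. \emph{Comm. S\'em. Math. Univ. Lund}, Tome suppl\'ementaire (1952).

\end{thebibliography}

\end{document}
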